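# The scalar Hanson–Wright inequality implies the Banach space one: a decomposition theorem for Gaussian chaos of order two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a random vector with bounded second-moment matrix that satisfies the Hanson–Wright inequality for real quadratic forms. We prove that $XX^T-\mathbb EXX^T$ is dominated in convex order by a Gaussian chaos. Hence $X$ satisfies the optimal Hanson–Wright inequality in every Banach space. No independence is assumed, so the result covers every centered vector with the convex concentration property. We also characterize, up to universal constants, the expected supremum of an arbitrary Gaussian chaos of order two.

## 1. Introduction

Throughout, $C$ is a universal constant that may change from line to line, and $g,g'$ are independent standard Gaussian vectors in $\mathbb R^n$. We write $\mathbb M$ for the real $n\times n$ matrices, with $\langle A,B\rangle=\operatorname{tr}A^TB$. The operator, Hilbert–Schmidt and nuclear norms are $\|\cdot\|_{\rm op}$, $\|\cdot\|_{\rm HS}$ and $\|\cdot\|_*$.

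Let $(a_{ij})$ be a symmetric matrix with entries in a normed space $F$, and let $Q(x)=\sum_{ij}a_{ij}x_ix_j$. Put

$$M=\mathbb E\|Q(g)-\mathbb EQ(g)\|,\qquad V=\sup_{|x|,|y|\le1}\Big\|\sum_{ij}a_{ij}x_iy_j\Big\|,$$

$$U=\sup_{|x|\le1}\mathbb E\Big\|\sum_{i\ne j}a_{ij}x_ig_j\Big\|+\sup_{\|z\|_{\rm HS}\le1}\Big\|\sum_{ij}a_{ij}z_{ij}\Big\|.$$

The Hanson–Wright inequality in Banach spaces is the estimate

$$\big(\mathbb E\|Q(X)-\mathbb EQ(X)\|^p\big)^{1/p}\le CK^2\big(M+\sqrt p\,U+pV\big),\qquad p\ge1.\tag{1}$$

### 1.1 Previous results

Adamczak, Latała and Meller [2] proved (1) with the additional term $\mathbb E\|\sum_{i\neq j}a_{ij}g_{ij}\|$, where the $g_{ij}$ are independent standard Gaussians. They treated two classes of centered vectors: those with independent $K$-subgaussian coordinates, and $K$-Lipschitz images of $g$. They also proved the reverse of (1) for $X=g$, and conjectured that the additional term is unnecessary.

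Bednorz, Martynek and Meller [6] proved this conjecture. With the comparison arguments of [2], this gives (1) for the same two classes. Zhao [21] obtained two-sided estimates for multilinear chaoses of every order, including those generated by independent coordinates with regular moments.

For real forms much more dependence is allowed. Adamczak [1] proved the scalar inequality for every centered $X$ with the *convex concentration property*:

$$\mathbb P(|f(X)-\mathbb Ef(X)|\ge t)\le2e^{-t^2/K^2}\quad\text{for all convex 1-Lipschitz } f.$$

His vector-valued result needs concentration for all Lipschitz functions. It controls the fluctuations of $\|Q(X)-\mathbb EQ(X)\|$ around its mean, but not the mean itself. To my knowledge, (1) was not known even for $p=1$ under a log-Sobolev inequality.

A basic difficulty is the lack of a description of $M$. Up to constants, $M$ equals

$$S(T)=\mathbb E\sup_{B\in T}\langle Bg,g'\rangle$$

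for $T=\{(f(a_{ij}))_{ij}:\|f\|_{F^*}\le1\}$. Talagrand [18, §15.1] discusses several ways to bound $S(T)$. One is chaining:

$$S(T)\le C\,\Gamma(T),\qquad \Gamma(T):=\gamma_2(T,\|\cdot\|_{\rm HS})+\gamma_1(T,\|\cdot\|_{\rm op}).\tag{2}$$

Here $\gamma_a(T,\|\cdot\|)=\inf\sup_{B\in T}\sum_{q\ge0}2^{q/a}\operatorname{dist}(B,F_q)$. The infimum is over sets $F_q\subset\mathbb M$ with $|F_0|=1$ and $|F_q|\le2^{2^q}$.

Another bound uses no cancellation. For a seminorm $\alpha$ on $\mathbb R^n$, let

$$T_\alpha=\{B\in\mathbb M:\ |\langle Bx,y\rangle|\le\alpha(x)\alpha(y)\text{ for all }x,y\}.$$

Trivially $S(T_\alpha)\le(\mathbb E\alpha(g))^2$. Neither bound can be reversed in general, and a further upper bound is given in [12]. Known lower bounds include Sudakov-type minorations in the Hilbert–Schmidt norm [18, §15.1] and, recently, in the operator norm [7]. I know of no earlier characterization of $S(T)$ for general $T$.

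### 1.2 New results

Write $X\in\mathrm{HW}(K)$ if $\Sigma=\mathbb EXX^T$ satisfies $\|\Sigma\|_{\rm op}\le K^2$ and, for all real symmetric $B$ and all $p\ge1$,

$$\big\|\langle BX,X\rangle-\operatorname{tr}B\Sigma\big\|_{L_p}\le K^2\big(\sqrt p\,\|B\|_{\rm HS}+p\|B\|_{\rm op}\big).\tag{3}$$

This is the moment form of the scalar Hanson–Wright inequality.

**Theorem 1.** *Let $X\in\mathrm{HW}(K)$. For every convex $\Psi:\mathbb M\to\mathbb R$,*

$$\mathbb E\Psi(XX^T-\Sigma)\le\mathbb E\Psi(CK^2g'g^T).\tag{4}$$

*Consequently (1) holds in every normed space, and for all $t>0$,*

$$\mathbb P\big(\|Q(X)-\mathbb EQ(X)\|\ge CK^2M+t\big)\le2\exp\Big(-\frac1C\min\Big\{\frac{t^2}{K^4U^2},\frac t{K^2V}\Big\}\Big).$$

**Theorem 2.** *For every bounded nonempty $T\subset\mathbb M$ there are a finite set $T_1\subset\mathbb M$ and a seminorm $\alpha$ such that*

$$T\subset T_1+T_\alpha,\qquad\Gamma(T_1)+(\mathbb E\alpha(g))^2\le CS(T).$$

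*Hence, up to universal constants,*

$$S(T)\asymp\inf\big\{\Gamma(T_1)+(\mathbb E\alpha(g))^2:\ T\subset T_1+T_\alpha\big\}.$$

Theorem 2 is an analogue of the majorizing measure theorem for chaos of order two. Theorem 1 is the quadratic analogue of Talagrand's subgaussian comparison theorem, in the convex-order form of van Handel [10].

**Remarks.**

1. By [16] and [1], Theorem 1 applies to both classes of [2] and to every centered vector with the convex concentration property. This includes all centered vectors satisfying a log-Sobolev or quadratic transportation inequality.

2. Hypothesis (3) is necessary: up to constants, it is the case $F=\mathbb R$ of (1).

3. The bound on $\Sigma$ cannot be dropped. Let $\eta\in\mathbb R^n$ have independent symmetric exponential coordinates clipped at $\pm n$, and let $X=(\lambda,\eta/\lambda)$. For large $\lambda$, (3) holds with a universal $K$. For $Q(x)=(x_0x_i)_{1\le i\le n}\in\ell_\infty^n$ and $p=1$, the left side of (1) is of order $\log n$, while $M+U+V\le C\sqrt{\log n}$.

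4. Theorem 1 does not follow from increment bounds alone. A matrix of independent standard Gaussians obeys the same scalar bounds as $XX^T-\Sigma$. Its nuclear norm is of order $n^{3/2}$, whereas $\mathbb E\|g'g^T\|_*\le n$.

The proofs have two parts. Section 3 shows that, for matrices of small nuclear norm, the independence of $g$ and $g'$ is irrelevant. Section 4 shows that chaining removes everything except a part of small nuclear norm. Sections 5 and 6 combine these facts.

## 2. An information integral

We write $D(\cdot\|\cdot)$ for relative entropy and $I(\cdot\,;\cdot)$ for mutual information. We use the chain rule and data processing freely. Couplings are realized on extensions of the given probability space. We also use four standard facts.

* **Entropy duality.** $D(\rho\|\mu)=\sup_f\{\int f\,d\rho-\log\int e^fd\mu\}$, over bounded measurable $f$.
* **Kantorovich duality** [19, Theorem 5.10]. Let $\xi,\eta$ be square integrable, with values in closed subsets of Euclidean spaces. Let $k$ be continuous with at most quadratic growth. The supremum of $\mathbb Ek(\xi,\eta)$ over couplings equals the infimum of $\mathbb E\phi(\xi)+\mathbb E\psi(\eta)$ over continuous integrable $\phi,\psi$ with $k(x,y)\le\phi(x)+\psi(y)$.
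* **Hypercontractivity** [15]. For $0<\varepsilon<1$, the operator $P_\varepsilon f(x)=\mathbb Ef(\varepsilon x+\sqrt{1-\varepsilon^2}\,g)$ satisfies $\|P_\varepsilon f(g)\|_{L_2}\le\|f(g)\|_{L_{1+\varepsilon^2}}$.
* **The I–MMSE formula** [9, Theorem 2]. Let $\theta$ be a square integrable vector in $\mathbb R^n$. Here and below, $N$ is a standard Gaussian vector independent of everything else. Put
$$I_\theta(s)=I(\theta;s\theta+N),\qquad m_\theta(s)=\mathbb E\big|\theta-\mathbb E[\theta\mid s\theta+N]\big|^2.$$
Then $I_\theta(s)=\int_0^sr\,m_\theta(r)\,dr$.

Define

$$J(\theta)=\int_0^\infty I_\theta(s)\frac{ds}{s^2}=\int_0^\infty m_\theta(s)\,ds,\qquad J(\theta\mid H)=\int_0^\infty I(\theta;s\theta+N\mid H)\frac{ds}{s^2}.$$

Thus $J(\theta\mid H)$ is the average of $J$ over the conditional laws of $\theta$ given $H$. Clearly $J(a\theta)=|a|J(\theta)$.

We have $I_\theta(s)\le\frac n2\log(1+s^2\mathbb E|\theta|^2/n)$, and $\int_0^\infty\log(1+a^2s^2)s^{-2}ds=\pi|a|$. Therefore

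$$J(\theta)\le\tfrac\pi2\big(n\,\mathbb E|\theta|^2\big)^{1/2}<\infty.\tag{5}$$

If $\xi_i=\sqrt2s\theta_i+N_i$ with independent noises, then $(\xi_1+\xi_2)/\sqrt2$ has the form $s(\theta_1+\theta_2)+N$. Hence

$$I_{\theta_1+\theta_2}(s)\le I(\theta_1,\theta_2;\xi_1,\xi_2)\le I_{\theta_1}(\sqrt2s)+I_{\theta_2}(\sqrt2s).$$

Integrating gives

$$J(\theta_1+\theta_2)\le\sqrt2\,\big(J(\theta_1)+J(\theta_2)\big).\tag{6}$$

Finally, let $w(\theta)=\sup\mathbb E\langle\theta,G\rangle$, over all couplings of $\theta$ with a standard Gaussian vector $G$.

The next two lemmas belong to the information-theoretic approach to the majorizing measure theorem of Liu [14] and Zadik [20]. The first adapts the area identity used in [20]. The second is a form of chaining with mutual information; compare [4].

**Lemma 3.** *Let $\tau$ be a random element of a finite set, and let $u_t\in\mathbb R^n$ and $c_t\in\mathbb R$. Then*

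$$J(u_\tau)\le2\Big(\mathbb E\max_t\big(\langle u_t,g\rangle-c_t\big)+\mathbb Ec_\tau\Big).\tag{7}$$

*Moreover, $J(\theta)\le3w(\theta)$ for every square integrable $\theta$.*

*Proof.* For $s\ge0$, let

$$f(s)=\max_t\Big\{\langle u_t-u_\tau,N\rangle-c_t+c_\tau-\frac s2|u_t-u_\tau|^2\Big\}\ge0.$$

The expression in braces differs from $\langle u_t,su_\tau+N\rangle-c_t-\frac s2|u_t|^2$ by a term independent of $t$. So its first maximizer $t_s$, in a fixed ordering, is a function of $su_\tau+N$. It follows that $\mathbb E|u_{t_s}-u_\tau|^2\ge m_{u_\tau}(s)$.

The function $f$ is piecewise affine, and $f'(s)=-\frac12|u_{t_s}-u_\tau|^2$ outside a finite set. Thus $\int_0^\infty|u_{t_s}-u_\tau|^2ds\le2f(0)$. Taking expectations proves (7).

By Kantorovich duality, (7) gives $J(\theta)\le2w(\theta)$ for finitely valued $\theta$. In general, choose finitely valued $\theta_k\to\theta$ in $L_2$. Then $w(\theta_k)\to w(\theta)$ by Cauchy–Schwarz, and $J(\theta-\theta_k)\to0$ by (5). Now (6) gives $J(\theta)\le2\sqrt2\,w(\theta)$. ∎

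Call $Y$ *1-subgaussian* if $\mathbb Ee^{\langle u,Y\rangle}\le e^{|u|^2/2}$ for all $u$.

**Lemma 4.** *Let $\theta$ be square integrable and $Y$ be 1-subgaussian, with any joint law. Put $i(s)=I(Y;s\theta+N)$. Then*

$$\mathbb E\langle\theta,Y\rangle\le4\Big(J(\theta)\int_0^\infty i(s)\frac{ds}{s^2}\Big)^{1/2}\le4J(\theta).$$

*Proof.* Let $\beta$ be an independent Brownian motion in $\mathbb R^n$. Put $\eta_r=r\theta+\beta_r$ and $\mathcal F_s=\sigma(\eta_r:r\le s^2)$. The Brownian bridge on $[0,s^2]$ is independent of $(\theta,Y,\eta_{s^2})$. So conditioning $(\theta,Y)$ on $\mathcal F_s$ is the same as conditioning on $\eta_{s^2}/s$, which has the form $s\theta+N$. In particular, $m_\theta$ is nonincreasing and $i$ is nondecreasing.

For $j\in\mathbb Z$, let $\theta_j$ and $Y_j$ be the conditional expectations of $\theta$ and $Y$ given $\mathcal F_{2^j}$. Entropy duality, extended to linear functions by truncation, gives $|\int y\,d\rho|^2\le2D(\rho\|P_Y)$. Hence $\mathbb E|Y_j|^2\le2i(2^j)$.

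Since $i\le I_\theta$, we have $Y_j\to0$ in $L_2$ as $j\to-\infty$. Since $m_\theta(s)\le n/s^2$, we have $\theta_j\to\theta$ in $L_2$ as $j\to\infty$. Telescoping $\mathbb E\langle\theta_j,Y\rangle=\mathbb E\langle\theta,Y_j\rangle$ yields

$$\mathbb E\langle\theta,Y\rangle=\sum_j\mathbb E\langle\theta_j-\theta_{j-1},Y_j\rangle\le\sum_j\sqrt{2\,m_\theta(2^{j-1})\,i(2^j)}.$$

By monotonicity, $\sum_j2^jm_\theta(2^{j-1})\le4J(\theta)$ and $\sum_j2^{-j}i(2^j)\le2\int_0^\infty i(s)s^{-2}ds$. Cauchy–Schwarz gives the first inequality, and $i\le I_\theta$ gives the second. ∎

## 3. Matrices of small nuclear norm

For a finitely valued random matrix $A$, define

$$W(A)=\sup\mathbb E\langle Ag,g'\rangle.$$

The supremum is over all couplings of $A$ with the pair $(g,g')$; the vectors $g$ and $g'$ remain independent of each other. We have

$$W(-A)=W(A^T)=W(A),\qquad W(A+A')\le W(A)+W(A').$$

If $A$ takes values in a finite set $T$, then $W(A)\le S(T)$. By Kantorovich duality,

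$$W(A)=\inf_{c:T\to\mathbb R}\Big\{\mathbb E\max_{B\in T}\big(\langle Bg,g'\rangle-c(B)\big)+\mathbb Ec(A)\Big\}.$$

Let $G$ be a standard Gaussian vector coupled arbitrarily with $A$. Apply (7) conditionally on $G$, with $u_B=BG$. Averaging over $G$ and minimizing over $c$ gives

$$J(AG\mid G)\le2W(A).\tag{8}$$

**Proposition 5.** *Let $A$ be a finitely valued random matrix and let $X,Y$ be 1-subgaussian. For any joint law of $(A,X,Y)$,*

$$\mathbb E\langle AX,Y\rangle\le C\big(W(A)+\mathbb E\|A\|_*\big).$$

*Proof.* **Step 1: an independent Gaussian vector.** Let $G'$ be standard Gaussian and independent of $A$, and put $\xi=sAG'+N$. Then

$$I(AG';\xi)=I(A;\xi)+I(G';\xi\mid A).$$

By independence, $I(A;\xi)\le I(A;\xi,G')=I(A;\xi\mid G')=I(AG';\xi\mid G')$. The second term equals $\frac12\mathbb E\log\det(\mathrm{Id}+s^2AA^T)$. Integrating against $s^{-2}ds$ and using (8), we get

$$J(AG')\le2W(A)+\tfrac\pi2\,\mathbb E\|A\|_*.\tag{9}$$

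**Step 2: a dependent Gaussian vector.** We claim that every standard Gaussian $G$ coupled with $A$ satisfies

$$J(AG)\le C\big(W(A)+\mathbb E\|A\|_*\big).\tag{10}$$

Let $\widetilde G$ be any standard Gaussian vector coupled with $(A,G)$. Let $G'$ be standard Gaussian and independent of $(A,G,\widetilde G)$. For $\varepsilon\in(0,1)$, put

$$H=\varepsilon G+\sqrt{1-\varepsilon^2}\,G',\qquad\theta=AH,\qquad\xi=s\theta+N,\qquad q=1+\varepsilon^2.$$

For bounded measurable $a,b$, Cauchy–Schwarz and hypercontractivity give

$$\mathbb Ee^{a(\widetilde G)/2+b(H)/q}=\mathbb E\big[e^{a(\widetilde G)/2}(P_\varepsilon e^{b/q})(G)\big]\le\big(\mathbb Ee^{a(\widetilde G)}\big)^{1/2}\big(\mathbb Ee^{b(H)}\big)^{1/q}.$$

We pass to the entropic form of this inequality, as in [8]. Let $\rho$ be a law on $\mathbb R^n\times\mathbb R^n$ with marginals $\rho_1,\rho_2$. Use the test function $a(x)/2+b(y)/q$ in entropy duality and optimize over $a$ and $b$. This gives

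$$\tfrac12D(\rho_1\|P_{\widetilde G})+\tfrac1qD(\rho_2\|P_H)\le D(\rho\|P_{\widetilde G,H}).$$

Take for $\rho$ the conditional law of $(\widetilde G,H)$ given $\xi$, and average. Since $(\widetilde G,H)\to\theta\to\xi$ is a Markov chain,

$$\tfrac12I(\widetilde G;\xi)+\tfrac1qI(H;\xi)\le I(\widetilde G,H;\xi)\le I(\theta;\xi)=I(H;\xi)+I(\theta;\xi\mid H).$$

All these terms are finite, $1-1/q\le\varepsilon^2$, and $I(H;\xi)\le I(\theta;\xi)$. Therefore

$$I(\widetilde G;\xi)\le2\varepsilon^2I(\theta;\xi)+2I(\theta;\xi\mid H).$$

The vector $H$ is standard Gaussian, so $J(\theta\mid H)\le2W(A)$ by (8). Also $\mathbb E\langle AG',\widetilde G\rangle=0$. Lemma 4 now gives

$$\varepsilon\,\mathbb E\langle AG,\widetilde G\rangle=\mathbb E\langle\theta,\widetilde G\rangle\le4\sqrt{2J(\theta)\big(\varepsilon^2J(\theta)+2W(A)\big)}\le6\varepsilon J(\theta)+\frac6\varepsilon W(A).$$

The law of $\theta$ does not depend on the choice of $\widetilde G$. Taking the supremum over $\widetilde G$, and using Lemma 3 and then (6), we obtain

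$$J(AG)\le18J(\theta)+\frac{18}{\varepsilon^2}W(A)\le26\varepsilon J(AG)+26J(AG')+\frac{18}{\varepsilon^2}W(A).$$

Choose $\varepsilon=1/52$. By (5), the first term on the right is finite and can be absorbed. Then (9) gives (10).

**Step 3: subgaussian vectors.** Lemmas 4 and 3 give $\mathbb E\langle AX,Y\rangle\le4J(AX)\le12w(AX)$. For any standard Gaussian $G$ coupled with $(A,X)$, Lemma 4 gives

$$\mathbb E\langle AX,G\rangle=\mathbb E\langle A^TG,X\rangle\le4J(A^TG).$$

Apply (10) to $A^T$ and take the supremum over $G$. ∎

## 4. Chaining up to a nuclear remainder

### 4.1 Truncated distances

We use matrix versions of the truncated distances in Talagrand's decomposition theorems [18]. For $j\in\mathbb Z$ and $B\in\mathbb M$ with singular values $\sigma_i(B)$, put

$$\varphi_j(B)=\sum_i\min\{1,4^j\sigma_i(B)^2\}=\min_{L\in\mathbb M}\big\{\operatorname{rank}L+4^j\|B-L\|_{\rm HS}^2\big\}.$$

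The second equality is the Eckart–Young theorem. These formulas show that

$$\varphi_j(B+B')\le2\varphi_j(B)+2\varphi_j(B'),\qquad\varphi_j\le4\varphi_{j-1}.\tag{11}$$

Let $R_j(B)$ be the part of the singular value decomposition of $B$ with singular values at most $2^{-j}$. Then

$$\|R_j(B)\|_{\rm op}\le2^{-j},\qquad\operatorname{rank}\big(B-R_j(B)\big)+4^j\|R_j(B)\|_{\rm HS}^2=\varphi_j(B).\tag{12}$$

For a probability measure $\nu$ on a finite set $T\subset\mathbb M$ and for $B\in T$, define

$$h_j^\nu(B)=-\log\sum_{B'\in T}\nu(B')e^{-\varphi_j(B-B')},\qquad\Phi_\nu(B)=\sum_{j\in\mathbb Z}2^{-j}h_j^\nu(B).$$

We have $0\le h_j^\nu\le\min\{n,4^j\operatorname{diam}_{\rm HS}(T)^2\}$, so the series converges uniformly. Thus $\nu\mapsto\Phi_\nu(B)$ is finite, continuous and convex.

**Lemma 6.** *If $A$ has law $\mu$ on $T$, then $\mathbb E\Phi_\mu(A)\le32W(A)$.*

*Proof.* We use the lower bound on mutual information of Haussler and Opper [11]. Let $G$ be standard Gaussian and independent of $A$. Put $O=(G,sAG+N)$ and

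$$\iota(s)=I(A;O)=I(AG;sAG+N\mid G).$$

Let $p_B$ be the density of $(G,sBG+N)$. Compare the true posterior of $A$ given $O$ with the probability vector proportional to $\mu(B)\sqrt{p_B(O)}$. Nonnegativity of relative entropy, followed by Jensen's inequality conditionally on $A$, gives

$$\iota(s)\ge-\mathbb E\log\sum_B\mu(B)\sqrt{\frac{p_B(O)}{p_A(O)}}\ge-\mathbb E\log\sum_B\mu(B)\int\sqrt{p_Ap_B}.$$

A Gaussian computation gives

$$\int\sqrt{p_Bp_{B'}}=\mathbb Ee^{-s^2|(B-B')G|^2/8}=\prod_i\Big(1+\frac{s^2}4\sigma_i(B-B')^2\Big)^{-1/2}.$$

For $s=2^{j+3}$ this is at most $e^{-\varphi_j(B-B')}$, because $\frac12\log(1+16x)\ge\min\{1,x\}$ for $x\ge0$. Hence $\mathbb Eh_j^\mu(A)\le\iota(2^{j+3})$. Since $\iota$ is nondecreasing, (8) yields

$$\mathbb E\Phi_\mu(A)\le8\sum_j2^{-j}\iota(2^j)\le16J(AG\mid G)\le32W(A).\qquad∎$$

**Lemma 7.** *Let $B$ and $(B_j)_{j\ge k}$ be matrices with $\|B-B_k\|_{\rm op}\le2^{-k}$. Then*

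$$\Big\|B-B_k-\sum_{j>k}R_j(B_j-B_{j-1})\Big\|_*\le40\sum_{j\ge k}2^{-j}\varphi_j(B-B_j).$$

*Proof.* Write $a_j=\varphi_j(B-B_j)$, $r_j=R_j(B_j-B_{j-1})$ and $L_j=B_j-B_{j-1}-r_j$. By (11) and (12), $\|r_j\|_{\rm op}\le2^{-j}$ and $\operatorname{rank}L_j\le2a_j+8a_{j-1}$.

Let $E=B-B_k-\sum_{j>k}r_j$, so that $\|E\|_{\rm op}\le2^{1-k}$. For every $l>k$,

$$E=\Big[(B-B_l)-R_l(B-B_l)+\sum_{k<j\le l}L_j\Big]+\Big[R_l(B-B_l)-\sum_{j>l}r_j\Big].$$

The first bracket has rank at most $10\sum_{j=k}^la_j$. The second has operator norm at most $2^{1-l}$. So at most $10\sum_{j=k}^la_j$ singular values of $E$ exceed $2^{1-l}$. Consequently

$$\|E\|_*=\int_0^{2^{1-k}}\#\{i:\sigma_i(E)>u\}\,du\le\sum_{l>k}2^{1-l}\cdot10\sum_{j=k}^la_j\le40\sum_{j\ge k}2^{-j}a_j.\qquad∎$$

### 4.2 Decomposition of a random matrix

Call a random matrix $Z$ *Bernstein* if

$$\mathbb Ee^{\langle R,Z\rangle}\le e^{\|R\|_{\rm HS}^2}\quad\text{whenever }\|R\|_{\rm op}\le1.$$

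Such a matrix is integrable and centered. The matrix $\frac12g'g^T$ is Bernstein, since its Laplace transform at such $R$ is $\prod_i(1-\sigma_i(R)^2/4)^{-1/2}$.

**Proposition 8.** *Every finitely valued random matrix $A$ can be written as $A=A_1+A_2$, where $A_1,A_2$ are functions of $A$ and:*

*(a) $\mathbb E\langle A_1,Z\rangle\le CW(A)$ for every Bernstein $Z$ coupled with $A$;*

*(b) $\mathbb E\|A_2\|_*+W(A_2)\le CW(A)$.*

*Proof.* Let $\mu$ be the law of $A$, let $T$ be its support, and write $h_j=h_j^\mu$. If $W(A)=0$, then $A$ is constant by Lemma 6, and we take $A_2=0$. Assume that $W(A)>0$.

We chain along random points, in the spirit of [5]. For $B\in T$, define the probability measure

$$\mu_{j,B}(B')=\mu(B')\,e^{h_j(B)-\varphi_j(B-B')}.$$

It satisfies

$$D(\mu_{j,B}\|\mu)+\int\varphi_j(B-B')\,d\mu_{j,B}(B')=h_j(B).\tag{13}$$

As $j\to-\infty$, $\mu_{j,B}\to\mu$. We may therefore fix $k$ such that $2^{-k}\ge\operatorname{diam}_{\rm op}T$ and, for all $B\in T$, the mean of $\mu_{k,B}$ is within $W(A)$ of $\mathbb EA$ in nuclear norm. Put

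$$\bar r_j(B)=\iint R_j(B'-B'')\,d\mu_{j,B}(B')\,d\mu_{j-1,B}(B''),$$

$$A_1=\mathbb EA+\sum_{j>k}\bar r_j(A),\qquad A_2=A-A_1.$$

The series converges absolutely by (12).

To prove (a), let

$$\psi_j(B',B'')=2^j\langle R_j(B'-B''),Z\rangle-4^j\|R_j(B'-B'')\|_{\rm HS}^2.$$

For fixed $B',B''$ we have $\mathbb Ee^{\psi_j}\le1$. By (11) and (12),

$$4^j\|R_j(B'-B'')\|_{\rm HS}^2\le2\varphi_j(A-B')+8\varphi_{j-1}(A-B'').$$

For each value of $(A,Z)$, apply entropy duality to $\mu_{j,A}\otimes\mu_{j-1,A}$ and $\mu\otimes\mu$, with test function $\psi_j$. Using (13), we get

$$2^j\langle\bar r_j(A),Z\rangle\le2h_j(A)+8h_{j-1}(A)+\log\iint e^{\psi_j}\,d\mu\,d\mu.$$

The last term has nonpositive expectation by Jensen's inequality. Summing over $j$, and using $\mathbb EZ=0$ and Lemma 6, gives

$$\mathbb E\langle A_1,Z\rangle\le6\,\mathbb E\Phi_\mu(A)\le CW(A).$$

To prove (b), fix $B\in T$ and apply Lemma 7 to independent random points $B_j\sim\mu_{j,B}$, $j\ge k$. Average over these points and use Jensen's inequality, (13) and the choice of $k$. This gives

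$$\|A_2\|_*\le W(A)+40\,\Phi_\mu(A).$$

So $\mathbb E\|A_2\|_*\le CW(A)$ by Lemma 6. Finally, (a) with $Z=\frac12g'g^T$ gives $W(A_1)\le CW(A)$. Hence $W(A_2)\le W(A)+W(-A_1)\le CW(A)$. ∎

## 5. Proof of Theorem 1

**Normalization.** By homogeneity, assume that $K=1/4$. Multiplying $X$ by an independent sign does not change $XX^T$, so assume also that $X$ is symmetric.

For a unit vector $u$, (3) with $B=uu^T$ gives $\mathbb E\langle u,X\rangle^{2p}\le(3pK^2)^p$ for integers $p\ge1$. Since $(2p)!\ge p!\,p^p$, we get $\mathbb Ee^{\lambda\langle u,X\rangle}\le e^{3K^2\lambda^2}$. Thus $X$ is 1-subgaussian.

Next we check that $Z=XX^T-\Sigma$ is Bernstein. Let $\|R\|_{\rm op}\le1$ and $h=\|R\|_{\rm HS}$. Applying (3) to the symmetric part of $R$ gives

$$\|\langle R,Z\rangle\|_{L_p}\le K^2\big(\sqrt p\,h+p\min\{1,h\}\big).$$

We have $p!\ge(p/e)^p$, $2eK^2\le\frac12$, and $(h/\sqrt p)^p\le e^{h^2}-1$ for $p\ge2$. Hence

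$$\mathbb Ee^{\langle R,Z\rangle}\le1+\sum_{p\ge2}(2eK^2)^p\big[(h/\sqrt p)^p+h^2\big]\le e^{h^2}.$$

**Convex order.** Let $A$ be any finitely valued random matrix coupled with $X$, and decompose it by Proposition 8. Then

$$\mathbb E\langle A,Z\rangle=\mathbb E\langle A_1,Z\rangle+\mathbb E\langle A_2X,X\rangle-\mathbb E\langle A_2,\Sigma\rangle.$$

The first term is at most $CW(A)$ by Proposition 8(a). The second is at most $C(W(A_2)+\mathbb E\|A_2\|_*)$ by Proposition 5. The third has absolute value at most $\mathbb E\|A_2\|_*$. By Proposition 8(b), there is a universal $C_0$ such that

$$\mathbb E\langle A,Z\rangle\le C_0W(A).$$

Suppose that $\Psi(z)=\max_{B\in T}(\langle B,z\rangle-c(B))$ with $T$ finite. Let $A$ be the first maximizer at $z=Z$. Then

$$\mathbb E\Psi(Z)=\mathbb E\langle A,Z\rangle-\mathbb Ec(A)\le C_0W(A)-\mathbb Ec(A)\le\mathbb E\Psi(C_0g'g^T).$$

The last step holds because $\langle A,C_0g'g^T\rangle-c(A)\le\Psi(C_0g'g^T)$ under every coupling. Every convex $\Psi:\mathbb M\to\mathbb R$ is an increasing limit of such functions. Monotone convergence proves (4).

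**Moments and tails.** Return to general $K$, and apply (4) to $\Psi(z)=\|\sum a_{ij}z_{ij}\|^p$. We have

$$2\sum_{ij}a_{ij}g_i'g_j=Q\Big(\frac{g+g'}{\sqrt2}\Big)-Q\Big(\frac{g-g'}{\sqrt2}\Big).\tag{14}$$

The triangle inequality therefore gives

$$\|Q(X)-\mathbb EQ(X)\|_{L_p(F)}\le CK^2\|Q(g)-\mathbb EQ(g)\|_{L_p(F)}.$$

By [6, Theorem 4.1], the last norm is at most $C(M+\sqrt pU+pV)$. The Appendix gives a short proof of this known estimate. This proves (1), and the tail bound follows from Markov's inequality. ∎

## 6. Proof of Theorem 2

If $T\subset T_1+T_\alpha$, then $S(T)\le C\Gamma(T_1)+(\mathbb E\alpha(g))^2$ by (2). It remains to construct the decomposition.

Write $S=S(T)$. For $B,B'\in T$,

$$S\ge\tfrac12\mathbb E|\langle(B-B')g,g'\rangle|\ge\tfrac1\pi\|B-B'\|_{\rm HS}.\tag{15}$$

If $S=0$, then $T$ is a singleton and we take $T_1=T$ and $\alpha=0$. So assume that $S>0$. In Steps 1–4 we also assume that $T$ is finite.

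**Step 1: a majorizing measure.** The function $(\mu,\nu)\mapsto\int\Phi_\nu\,d\mu$ is continuous, linear in $\mu$ and convex in $\nu$. The minimax theorem and Lemma 6 give

$$\min_\nu\max_{B\in T}\Phi_\nu(B)=\max_\mu\min_\nu\int\Phi_\nu\,d\mu\le\max_\mu\int\Phi_\mu\,d\mu\le32S.$$

Fix a minimizer $\nu$ and an integer $k$ with $4S\le2^{-k}<8S$. Put $m_k(B)=1$, and $m_j(B)=\lceil h_j^\nu(B)\rceil+1$ for $j>k$. Let $\ell_j(B)=\sum_{i=k}^jm_i(B)$. Then

$$\sum_{j\ge k}2^{-j}\ell_j(B)=2\sum_{j\ge k}2^{-j}m_j(B)\le CS\qquad(B\in T).\tag{16}$$

**Step 2: nets.** Fix $j>k$ and an integer $m\ge1$. For $B\in T$ with $m_j(B)=m$, consider the ball

$$\mathcal B(B)=\{B'\in T:\varphi_j(B-B')\le m\}.$$

We have $e^{1-m}\le e^{-h_j^\nu(B)}\le\nu(\mathcal B(B))+e^{-m}$, so $\nu(\mathcal B(B))\ge e^{-m}$.

Among these points $B$, choose a maximal family $\mathcal N_{j,m}$ with pairwise disjoint balls. Then $|\mathcal N_{j,m}|\le e^m$. By maximality and (11), each $B\in T$ has a point $\pi_j(B)\in\mathcal N_{j,m_j(B)}$ with

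$$\varphi_j(B-\pi_j(B))\le4m_j(B).\tag{17}$$

Fix $B^0\in T$ and put $\pi_k(B)=B^0$. By (15), $\|B-B^0\|_{\rm HS}\le2^{-k}$, so (17) also holds for $j=k$. Define

$$r_j(B)=R_j\big(\pi_j(B)-\pi_{j-1}(B)\big),\qquad f(B)=B^0+\sum_{j>k}r_j(B),$$

$$T_1=f(T),\qquad T_2=\{B-f(B):B\in T\}.$$

Then $T\subset T_1+T_2$. Lemma 7, (16) and (17) give

$$\max_{E\in T_2}\|E\|_*\le CS.\tag{18}$$

**Step 3: the chaining part.** For $q\ge0$, let $F_q$ be the set of partial sums $B^0+\sum_{k<i\le j}r_i(B)$ with $B\in T$, $j\ge k$ and $\ell_j(B)\le2^q$.

Such a sum is determined by the sequence $(m_k(B),\dots,m_j(B))$ and the points $\pi_i(B)$, $k<i\le j$. There are at most $2^{2^q}$ sequences of positive integers with sum at most $2^q$. For each of them there are at most $e^{2^q}$ choices of points. Hence $F_0=\{B^0\}$ and $|F_q|\le2^{2^{q+2}}$.

For $a\in\{1,2\}$ and any norm,

$$\sum_{q\ge0}2^{q/a}\operatorname{dist}(f(B),F_q)\le\sum_{q\ge0}2^{q/a}\sum_{j:\,\ell_j(B)>2^q}\|r_j(B)\|\le C\sum_{j>k}\ell_j(B)^{1/a}\|r_j(B)\|.$$

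By (11), (12) and (17),

$$\|r_j(B)\|_{\rm op}\le2^{-j},\qquad\|r_j(B)\|_{\rm HS}\le C2^{-j}\ell_j(B)^{1/2}.$$

By (16), the sum above is thus at most $CS$ for $a=1$ with the operator norm, and for $a=2$ with the Hilbert–Schmidt norm. The sequence $F_0,F_0,F_0,F_1,F_2,\dots$ has the required cardinalities. Therefore $\Gamma(T_1)\le CS$.

**Step 4: the seminorm.** By (2), $S(T_2)\le S(T)+S(-T_1)\le CS$. Fix $E_0\in T_2$. Symmetry of the process and (18) give

$$S(T_2\cup-T_2)\le2S(T_2)+\mathbb E|\langle E_0g,g'\rangle|\le CS.$$

Put $\kappa(x,y)=\max_{E\in T_2}|\langle Ex,y\rangle|$. Let $(G_1,G_2)$ be any coupling of two standard Gaussian vectors. Then $\kappa(G_1,G_2)=\langle AG_1,G_2\rangle$ for a random $A\in T_2\cup-T_2$. Proposition 5 and (18) give

$$\mathbb E\kappa(G_1,G_2)\le CS.$$

By Kantorovich duality, there are functions $\phi,\psi$ and a universal $C_1$ such that

$$\kappa(x,y)\le\phi(x)+\psi(y)\quad\text{for all }x,y,\qquad\mathbb E\phi(g)+\mathbb E\psi(g)\le C_1S.$$

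Since $\kappa\ge0$, we may move a constant from one function to the other and assume that $\phi,\psi\ge0$.

The set $\Omega=\{x:\phi(x)+\psi(x)\le4C_1S\}$ has Gaussian measure at least $3/4$, and $\kappa\le8C_1S$ on $\Omega\times\Omega$. The function $\kappa$ is a seminorm in each variable. So the same bound holds with $\Omega$ replaced by its closed symmetric convex hull.

Let $\alpha_0$ be the gauge of this hull. It is a seminorm, and $\kappa(x,y)\le8C_1S\,\alpha_0(x)\alpha_0(y)$. Since $\mathbb P(\alpha_0(g)\le1)\ge3/4$, comparability of the median and mean of a Gaussian seminorm [13, §3.1] gives $\mathbb E\alpha_0(g)\le C$. Thus $\alpha=\sqrt{8C_1S}\,\alpha_0$ satisfies $T_2\subset T_\alpha$ and $(\mathbb E\alpha(g))^2\le CS$.

**Step 5: bounded sets.** For general bounded $T$, put $\delta=S/n$ and choose a finite $\delta$-net $T'\subset T$ in operator norm. Decompose $T'\subset T_1+T_\alpha$ as above, and let $\alpha'=\alpha+\sqrt\delta\,|\cdot|$. Then $T\subset T_1+T_{\alpha'}$ and $\mathbb E\alpha'(g)\le\mathbb E\alpha(g)+\sqrt S$. Since $S(T')\le S$, the proof is complete. ∎

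## Appendix. The Gaussian case of (1)

This result is due to Bednorz, Martynek and Meller [6]. We include a different short proof, so that our arguments depend only on published results. The Gaussian smoothing of $x$ below is suggested by the entropy estimates in [2].

Let $T=\{(f(a_{ij}))_{ij}:\|f\|_{F^*}\le1\}$, and put

$$\Lambda=\mathbb E\sup_{B\in T,\,|x|\le1}\langle Bx,g\rangle,\qquad b(x)=\mathbb E\sup_{B\in T}\langle Bx,g\rangle,\qquad h=\sup_{B\in T}\|B\|_{\rm HS}.$$

The Borell–Arcones–Giné estimate ([3]; see [2, (3)]) states that

$$\|Q(g)-\mathbb EQ(g)\|_{L_p(F)}\le C(M+\sqrt p\,\Lambda+pV).$$

Let $(A,x)$ be a measurable maximizer in the definition of $\Lambda$, as a function of $g$. Put $y=x+p^{-1/2}g'$. Then $I(g;y)=I(x;y)\le p/2$.

Talagrand's transportation inequality [17] says that any law $\rho$ can be coupled with $P_g$ at mean squared distance at most $2D(\rho\|P_g)$. Apply it conditionally on $y$. We obtain a standard Gaussian $\tilde g$, independent of $y$, with $\mathbb E|g-\tilde g|^2\le p$.

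Since $g'$ is independent of $(A,x,g)$, we have $\mathbb E|Ay|^2\le V^2+h^2/p$ and

$$\Lambda=\mathbb E\langle Ay,g\rangle\le\mathbb Eb(y)+\sqrt p\,\big(\mathbb E|Ay|^2\big)^{1/2}\le\sup_{|z|\le1}b(z)+\frac{S(T)}{\sqrt p}+\sqrt p\,V+h.$$

By (14), $S(T)\le M$. For $|z|\le1$, the diagonal terms contribute at most $h\,\mathbb E(\sum_i z_i^2g_i^2)^{1/2}\le h$ to $b(z)$, so $b(z)\le U$. Hence $\sqrt p\,\Lambda\le M+2\sqrt p\,U+pV$, as required. ∎
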